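\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\op}{\overline\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\gen}{\mathfrak g}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Absence of eigenvalues on coverings of surfaces]{Absence of eigenvalues on coverings of compact Riemannian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
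We establish two results on periodic operators in dimension two. The first is that the Laplacian on the universal cover of a closed Riemannian surface with infinite fundamental group has no $L^2$ eigenfunctions. There is no assumption on the curvature, periodic electric and magnetic potentials may be added, and the same holds on every normal covering whose deck group has a finite index subgroup that maps onto $\Z$. On infinite abelian coverings the spectrum is purely absolutely continuous. The second result concerns vector bundles. It bounds the von Neumann dimension of any eigenspace by that of the holomorphic and antiholomorphic $L^2$ sections, and the bound is sharp.

The method comes from the Calder\'on problem on surfaces. We conjugate by a harmonic weight which need not be Morse, so that only holomorphic data survive as the parameter grows. The main new point is that, along suitable values of the parameter, every critical point of the weight contributes to the resulting oscillatory integral with a positive sign.
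\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
An $L^2$ eigenfunction of a periodic operator describes a wave that stays localized in a medium without defects. Periodic Schr\"odinger operators on $\R^n$ have no such eigenfunctions. Much less is known when $\R^n$ is replaced by a covering of a compact manifold. A basic question is whether the Laplacian on the universal cover can have eigenvalues.

We answer this question in dimension two. The tool is an idea that C\^arstea, Liimatainen and Tzou \cite{CLT} introduced for an inverse problem. They showed that harmonic weights with arbitrary critical points can be used to pass from a Schr\"odinger equation with an unknown potential to the holomorphic functions of the underlying surface. We use such weights to pass from eigenfunctions to holomorphic sections.

\subsection{Eigenvalues on covering surfaces}
Let $\Sigma$ be a closed connected smooth Riemannian surface, and let $M\to\Sigma$ be a connected normal covering with deck group $G$. We lift objects from $\Sigma$ to $M$ without changing notation. Given a smooth real $1$-form $A$ and a function $V\in L^\infty(\Sigma)$, consider
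\begin{equation}\label{eq:H}
H=(d+iA)^*(d+iA)+V\quad\text{on }L^2(M).
\end{equation}

\begin{theorem}[Absence of eigenvalues]\label{thm:scalar}
Assume that a finite index subgroup of $G$ admits a homomorphism onto $\Z$. If $\lambda\in\C$ and $u\in L^2(M)$ satisfy $Hu=\lambda u$, then $u=0$.

In particular, the Laplacian on the universal cover of a closed Riemannian surface with infinite fundamental group has no eigenvalues.
\end{theorem}

The hypothesis on $G$ also holds for all infinite finitely generated solvable groups and for free groups. The theorem fails in dimension three. The manifold $\R^2\times S^1$ with the metric $dx^2+dy^2+(d\theta-x\,dy)^2$ is a $\Z^2$-covering of a compact nilmanifold. On functions $e^{i\theta}u(x,y)$ its Laplacian is the Landau Hamiltonian plus a constant, and so it has eigenvalues.

\begin{corollary}\label{cor:ac}
If $G$ is infinite and abelian and $V$ is real, then the spectrum of $H$ is purely absolutely continuous.
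\end{corollary}

This applies, for example, to complete embedded triply periodic surfaces in $\R^3$ with compact quotient. There is also a consequence for compact surfaces.

\begin{corollary}\label{cor:mult}
Let $\Sigma_n\to\Sigma$ be finite Riemannian coverings of degree $d_n$, where $\pi_1(\Sigma)$ is infinite. Assume that the length of the shortest noncontractible loop of $\Sigma_n$ tends to infinity. Then for every $\Lambda>0$
\[
\max_{\lambda\le\Lambda}\ \dim_\C\ker(\Delta_{\Sigma_n}-\lambda)=o(d_n).
\]
\end{corollary}

For non-abelian $G$ we do not exclude singular continuous spectrum.

\subsubsection{Earlier results}
When $\Sigma$ is a torus and $M=\R^2$, absolute continuity is known. Thomas \cite{Tho} introduced the method of complex quasimomenta for $\Delta+V$. Magnetic potentials in the plane were treated by Birman and Suslina \cite{BS}, and variable metrics by Morame \cite{Mor}; see also \cite{KL} and the survey \cite{Kuc}. These proofs use linear weights, which have no critical points. In higher genus every harmonic $1$-form has zeros.

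Periodic operators on general coverings were studied by Kobayashi, Ono and Sunada \cite{KOS}, who showed that eigenvalues can occur. For simply connected manifolds, the positive results that we know require restrictions on the curvature \cite{Xav,DG} or a special geometry \cite{BMP}. Negative curvature by itself does not exclude eigenvalues \cite{Don}. To our knowledge, Theorem \ref{thm:scalar} was open even for universal covers of closed surfaces of variable negative curvature, and Corollary \ref{cor:ac} was open in genus at least two. Letrouit and Machado \cite{LM} proved sublinear multiplicity bounds near the bottom of the spectrum of negatively curved surfaces. Corollary \ref{cor:mult} is restricted to coverings and gives no rate, but it holds in the bulk of the spectrum and for any metric.

The analogous statement for graphs is false. Eigenvalues occur on universal covering trees \cite{Aom} and on the lamplighter group \cite{GZ}, although the latter maps onto $\Z$. Monotone labellings, such as those given by maps onto $\Z$, were used in \cite{BSV} to bound atoms of spectral measures of graphs.

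\subsection{Operators on vector bundles}
Let now $\Sigma$ be oriented, and let $E\to\Sigma$ be a Hermitian vector bundle with a smooth unitary connection $\nabla=\nabla^{1,0}+\nabla^{0,1}$. We write $\dim$ for the von Neumann dimension with respect to $G$, recalled in Section \ref{sec:dim}. Set
\[
h^+=\dim\ker\nabla^{0,1},\qquad h^-=\dim\ker\nabla^{1,0},
\]
where the kernels are taken in $L^2(M;E)$.

\begin{theorem}\label{thm:bundle}
Assume that $G$ admits a homomorphism onto $\Z$. Let $H=\nabla^*\nabla+V$ on $L^2(M;E)$, where $V\in L^\infty(\Sigma;\operatorname{End}E)$. Then
\[
\dim\ker(H-\lambda)\le h^++h^-\qquad\text{for all }\lambda\in\C .
\]
\end{theorem}

The right side depends neither on $V$ nor on $\lambda$. For line bundles one of $h^\pm$ vanishes (Lemma \ref{lem:line}), and equality holds for the zero modes of a Pauli operator. On the universal cover this gives an exact threshold for the magnetic flux.

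\begin{corollary}\label{cor:flux}
Let $M$ be the universal cover of an oriented surface $\Sigma$ of genus $\gen\ge2$, and let $E$ be a line bundle. If $|\deg E|\le\gen-1$, then $H$ has no eigenvalues for any $\nabla$ and $V$. If $|\deg E|>\gen-1$, then for every $\nabla$ there is a smooth real $V$ for which $H$ has an eigenvalue.
\end{corollary}

For constant curvature and constant magnetic field this is the familiar threshold for Landau levels on the hyperbolic plane.

\subsubsection{Sketch of the proof of Theorem \ref{thm:bundle}}
A homomorphism $G\to\Z$ determines a harmonic function $\phi$ on $M$ with periodic differential. We first show that conjugating by $e^{t\phi}$ cannot decrease the dimension of the kernel. This is a version of the argument of Thomas, in which Floquet theory is replaced by subharmonicity of the Fuglede--Kadison determinant. Related uses of subharmonicity and of twisting appear in \cite{CS,Luc2}.

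It remains to study the conjugated equation for large $t$. If $\psi$ is a local harmonic conjugate of $\phi$, this equation has the form
\[
\op\big(e^{-2it\psi}\p w\big)=e^{-2it\psi}\,(\text{potential})\,w .
\]
This factorization underlies the complex geometrical optics solutions of Bukhgeim \cite{Buk} and Guillarmou--Tzou \cite{GT}, whose phases are Morse. Here the phase is imposed by the covering. It can have a single critical point of maximal order, as happens for some square-tiled surfaces. Following \cite{CLT}, we work with the degenerate phase itself, and we keep track of the order to which holomorphic amplitudes vanish at its critical points.

The Carleman estimate of \cite{CLT} is not directly available. It uses a strictly subharmonic correction of the weight, and no periodic function is strictly subharmonic. Instead we observe that $e^{-2it\psi}\p w$ is close to a holomorphic form $\alpha$, and that the equation forces
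\begin{equation}\label{eq:sketch}
\int e^{2it\psi}\langle\alpha,\beta\rangle
\end{equation}
to be small for all holomorphic forms $\beta$. We choose $t$ so that $e^{it\psi}$ is almost periodic under $G$ and almost equal to $1$ at the critical points. Then the leading part of \eqref{eq:sketch} is a positive form in the jets of $\alpha$ and $\beta$ at these points. It degenerates only when $\alpha$ is divisible by $\p\phi$. This accounts for $h^+$, while $h^-$ comes from recovering $w$ from $\p w$.

\subsubsection{Organization of the paper}
Section \ref{sec:dim} shows that kernels persist under exponential weights. In Section \ref{sec:cgo} we factorize the conjugated operator and choose the holomorphic amplitudes. The oscillatory integrals are analysed in Section \ref{sec:asym}. Theorem \ref{thm:bundle} is proved in Section \ref{sec:proof}, and the other results are deduced in Section \ref{sec:cor}. The Appendix contains a local calculation.

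\section{Von Neumann dimension and exponential weights}\label{sec:dim}
Until Section \ref{sec:cor} we work under the hypotheses of Theorem \ref{thm:bundle}. Sobolev norms on $M$ are defined by lifting from $\Sigma$, so the usual elliptic estimates hold globally. An unmarked norm is an $L^2$ or $\ell^2$ norm.

\subsection{Von Neumann dimension}
A \emph{module} is a closed $G$-invariant subspace of the $L^2$ sections of a lifted Hermitian bundle, or of its $\ell^2$ sections over the preimage of a finite set. A \emph{morphism} is a bounded linear map commuting with $G$. Let $\mathcal F$ be a fundamental domain. The von Neumann trace is $\tr_GB=\tr(1_{\mathcal F}B1_{\mathcal F})$, and $\dim W=\tr_G\Pi_W$, where $\Pi_W$ is the orthogonal projection onto $W$. We use the following standard facts, see \cite{Ati} and \cite[Chapter 1]{Luc}.

\begin{enumerate}
\item[(D1)] We have $\dim W=0$ only for $W=0$. The dimension is additive for orthogonal sums, and continuous along decreasing sequences of modules of finite dimension.
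\item[(D2)] If $B:W\to W'$ is a morphism, then $\dim W=\dim\ker B+\dim\overline{BW}$.
\item[(D3)] Let $T$ be either $H-\lambda$ or a smooth first order elliptic operator lifted from $\Sigma$. Then the spectral subspaces of $T^*T$ and $TT^*$ for bounded intervals have finite dimension.
\end{enumerate}
For (D3), note that on such a subspace the $H^2$ norm, and hence the supremum norm, is bounded by the $L^2$ norm. By (D1) and (D3),
\begin{equation}\label{eq:small}
\dim\ran 1_{(0,\kappa^2)}(T^*T)\to0\quad\text{as }\kappa\to0 .
\end{equation}
The same holds if $T$ is a morphism defined on a module of finite dimension.

\subsection{Persistence of kernels}
Fix a homomorphism $\rho$ of $G$ onto $\Z$. It defines a nonzero class in $H^1(\Sigma;\R)$. Let $\omega$ be the harmonic representative. On $M$ we have $\omega=d\phi$, where $\phi$ is harmonic and $\phi(\gamma x)=\phi(x)+\rho(\gamma)$.

Let $T$ be as in (D3), of order $m\in\{1,2\}$. For $\zeta\in\C$ the differential operator
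\[
T(\zeta)=e^{-i\zeta\phi}\,T\,e^{i\zeta\phi}
\]
is lifted from $\Sigma$. We consider it as a map $H^m\to L^2$.

\begin{proposition}\label{prop:persist}
For every $\zeta\in\C$ we have $\dim\ker T(\zeta)\ge\dim\ker T$.
\end{proposition}

\begin{proof}
Let $c=\dim\ker T$. For real $\zeta$, multiplication by $e^{-i\zeta\phi}$ is unitary, commutes with $1_{\mathcal F}$, and maps $\ker T$ onto $\ker T(\zeta)$. Hence $\dim\ker T(\zeta)=c$ for real $\zeta$.

Fix $R>0$. We first reduce to modules of finite dimension when $|\zeta|\le R$. Let $\Pi$ and $\Pi'$ be the spectral projections of $T^*T$ and $TT^*$ for $[0,\Lambda]$. By the polar decomposition, $T$ is a bijection from $(1-\Pi)H^m$ onto $(1-\Pi')L^2$. By the elliptic estimate and interpolation, the norm of its inverse from $L^2$ to $H^{m-1}$ tends to zero as $\Lambda\to\infty$. The operator $T(\zeta)-T$ has order $m-1$ and is polynomial in $\zeta$. So for large $\Lambda$ the block
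\[
T_{22}(\zeta)=(1-\Pi')T(\zeta):(1-\Pi)H^m\to(1-\Pi')L^2
\]
is invertible for $|\zeta|\le R+1$. With the analogous notation for the other blocks, the Schur complement
\[
S(\zeta)=T_{11}-T_{12}T_{22}^{-1}T_{21}:\ran\Pi\to\ran\Pi'
\]
is a holomorphic family of morphisms. The map $\Pi$ is an isomorphism of $\ker T(\zeta)$ onto $\ker S(\zeta)$.

For $0<\delta<1/2$ let $f_\delta(\zeta)=\tr_G\log(S^*S+\delta)$, with the trace taken on $\ran\Pi$. This function is subharmonic by a standard computation, compare \cite{HS}. Indeed, if $Q=(S^*S+\delta)^{-1}$ and $S'=\p_\zeta S$, then $\p_\zeta f_\delta=\tr_G(QS^*S')$ and
\[
\p_{\bar\zeta}\p_\zeta f_\delta=\tr_G\big(QS'^*(1-SQS^*)S'\big)
=\delta\,\tr_G\big(QS'^*(SS^*+\delta)^{-1}S'\big)\ge0 .
\]
There is $C$, independent of $\delta$, such that $f_\delta\le C$ for $|\zeta|\le R$, and $f_\delta\le C+c\log\delta$ on $[-R,R]$. Let $\zeta$ be a nonreal point with $|\zeta|<R$, and let $\varpi_R(\zeta)$ be the harmonic measure of $[-R,R]$ in the half disc containing $\zeta$. The maximum principle gives
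\[
f_\delta(\zeta)\le C+c\,\varpi_R(\zeta)\log\delta .
\]
By the spectral theorem and dominated convergence, $f_\delta(\zeta)/\log\delta\to\dim\ker S(\zeta)$ as $\delta\to0$. Thus $\dim\ker T(\zeta)\ge c\,\varpi_R(\zeta)$. Finally $\varpi_R(\zeta)\to1$ as $R\to\infty$.
\end{proof}

\section{Complex geometrical optics with degenerate phases}\label{sec:cgo}

\subsection{The conjugated equation}
Our convention for the Hodge star is $\star dz=-i\,dz$. The form $\Theta=\omega+i\star\omega$ is holomorphic. Let $Z\subset\Sigma$ be its finite set of zeros, and let $m_p\ge0$ be its order of vanishing at $p\in\Sigma$. Near each $p$ there is a holomorphic coordinate $z$, centered at $p$, such that
\begin{equation}\label{eq:chart}
\Theta=d\big(z^{m_p+1}\big),\qquad \star\omega=d\im z^{m_p+1}.
\end{equation}
We fix such coordinates and lift them to $M$.

\begin{lemma}\label{lem:rec}
There are numbers $t_n\to+\infty$, real harmonic $1$-forms $\eta_n$ tending to zero in $C^\infty(\Sigma)$, and smooth maps $e_n:\Sigma\to\{|z|=1\}$ such that
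\[
e_n^{-1}de_n=i(t_n\star\omega-\eta_n),\qquad e_n(p)\to1\ \text{ for all }p\in Z .
\]
\end{lemma}

\begin{proof}
Fix a base point $p_0$, a basis of $H_1(\Sigma;\Z)$, and a path from $p_0$ to each point of $Z$. By Dirichlet's approximation theorem there are $t_n\to+\infty$ such that the integrals of $t_n\star\omega$ over these finitely many curves tend to zero modulo $2\pi\Z$. Hence there are real harmonic forms $\eta_n\to0$ for which $t_n\star\omega-\eta_n$ has periods in $2\pi\Z$. Set $e_n(x)=\exp\big(i\int_{p_0}^x(t_n\star\omega-\eta_n)\big)$.
\end{proof}

Write $D=\nabla^{1,0}$ and $\op=\nabla^{0,1}$. For a real $1$-form $\eta$ let
\[
D_\eta=D+i\eta^{1,0},\qquad \op_\eta=\op+i\eta^{0,1}.
\]
The adjoint of $D_\eta$ acts on $E$-valued $(1,0)$-forms and equals $i\star\op_\eta$. The operators $\nabla^*\nabla$ and $2D^*D$ differ by a curvature term. Thus
\[
H-\lambda=2D^*D+q,\qquad q\in L^\infty(\Sigma;\operatorname{End}E).
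\]
Define the module
\begin{equation}\label{eq:Nn}
N_n=\big\{w\in H^2(M;E):\ 2D_{-\eta_n}^*\big(e_n^{-2}D_{\eta_n}w\big)+e_n^{-2}qw=0\big\}.
\end{equation}

\begin{lemma}\label{lem:conj}
For every $n$ we have $\dim\ker(H-\lambda)\le\dim N_n$.
\end{lemma}

\begin{proof}
Since $\omega^{1,0}=i(\star\omega)^{1,0}$, we have $e^{-t\phi}De^{t\phi}=D_{t\star\omega}$ for real $t$. Taking adjoints and changing the sign of $t$ gives $e^{-t\phi}D^*e^{t\phi}=D^*_{-t\star\omega}$. By Lemma \ref{lem:rec}, $D_{\pm t_n\star\omega}=e_n^{\mp1}D_{\pm\eta_n}e_n^{\pm1}$. Therefore
\[
e^{-t_n\phi}(H-\lambda)e^{t_n\phi}=2e_nD^*_{-\eta_n}e_n^{-2}D_{\eta_n}e_n+q .
\]
Multiplication by $e_n$ maps the kernel of this operator isomorphically onto $N_n$. Now apply Proposition \ref{prop:persist} with $\zeta=-it_n$.
\end{proof}

\subsection{Choices for the amplitudes}
We sort the holomorphic forms by their vanishing on $Z$. Let
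\[
\sigma_1<\dots<\sigma_k<\sigma_{k+1}=1
\]
be the list consisting of $1$ and of the numbers $(a+1)/(m_p+1)$, where $p\in Z$ and $0\le a<m_p$ is an integer. If $Z$ is empty, then $k=0$. Let $a_j(p)$ be the least integer $a\ge0$ with $(a+1)/(m_p+1)\ge\sigma_j$. Then $a_j(p)\le m_p$. For $j\le k$ put
\[
Z_j=\Big\{p\in Z:\ \frac{a_j(p)+1}{m_p+1}=\sigma_j\Big\}.
\]
We have $a_{j+1}=a_j+1$ on $Z_j$, and $a_{j+1}=a_j$ elsewhere.

Let $L_j\to\Sigma$ be the holomorphic line bundle with local frames $z^{a_j(p)}dz$, equipped with any smooth Hermitian metric. Thus $L_1$ is the canonical bundle, and $\Theta$ is a global frame of $L_{k+1}$. We regard a section of $E\otimes L_j$ as an $E$-valued $(1,0)$-form, written near $p$ as $\alpha=z^{a_j(p)}f\,dz$. We denote by $\|\alpha\|_{s,j}$ its $H^s$ norm as a section of $E\otimes L_j$, and by $\|\alpha\|$ its $L^2$ norm as a form. Then $\|\alpha\|\le C\|\alpha\|_{0,j}$.

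For $j\le k$ let $\ell_j\alpha$ be the family, indexed by the points of $M$ lying above $Z_j$, with entries
\begin{equation}\label{eq:ell}
\Big(\frac{2\pi\,\Gamma(\sigma_j)}{(m_p+1)\,\Gamma(1-\sigma_j)}\Big)^{1/2}f(0).
\end{equation}
The constant is positive, and $\|\ell_j\alpha\|\le C\|\alpha\|_{2,j}$.

Let $F_j(\eta)$ be the kernel of $\op_\eta$ in $L^2(M;E\otimes L_j)$, and let $F_j=F_j(0)$. Then
\[
F_j(\eta)\subset F_1(\eta)=\ker D_\eta^* .
\]
On $F_j$ all the norms $\|\cdot\|_{s,j}$, $s\ge0$, are equivalent to $\|\cdot\|$. This follows from elliptic regularity and from Cauchy's formula in a holomorphic frame of $E$, which bounds $f$ near $z=0$ by its values on an annulus. For the same reason,
\begin{equation}\label{eq:filt}
\ker\big(\ell_j|_{F_j}\big)=F_{j+1},\qquad \dim F_{k+1}=h^+ .
\end{equation}
The second identity holds because the elements of $F_{k+1}$ are the products of $\Theta$ with holomorphic $L^2$ sections of $E$.

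The amplitudes that we need belong to $F_j(\pm\eta_n)$. The next result compares these two spaces up to an error of small dimension.

\begin{proposition}\label{prop:amp}
For every $\eps>0$ there is $c>0$ with the following property. For all large $n$ and $1\le j\le k$ there are mutually orthogonal modules $W_{j,n}\subset F_j$ and morphisms $J^\pm_{j,n}:W_{j,n}\to F_j(\pm\eta_n)$ such that
\begin{gather}
\dim\Big(F_1\ominus\bigoplus_{j=1}^kW_{j,n}\Big)\le h^++3k\eps,\label{eq:amp1}\\
\|\ell_jv\|\ge c\|v\|,\qquad \|J_{j,n}^\pm v-v\|_{7,j}\le o(1)\|v\|\qquad(v\in W_{j,n}).\label{eq:amp2}
\end{gather}
Here $o(1)\to0$ as $n\to\infty$, uniformly in $v$.
\end{proposition}

\begin{proof}
Fix $j$, and let $T$ be the operator $\op$ on $E\otimes L_j$. Since $(\star\omega)^{0,1}=i\omega^{0,1}$, we have $\op_{t\star\omega}=T(it)$. Moreover, $\op_{\pm t_n\star\omega}$ is conjugate to $\op_{\pm\eta_n}$ by $e_n^{\pm1}$. Proposition \ref{prop:persist} therefore gives
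\begin{equation}\label{eq:nodrop}
\dim F_j(\pm\eta_n)\ge\dim F_j .
\end{equation}

In this paragraph orthogonality refers to $L^2(M;E\otimes L_j)$. By \eqref{eq:small}, choose $\kappa>0$ such that $S=\ran1_{(0,\kappa^2)}(T^*T)$ has dimension at most $\eps$. If $\alpha\in F_j(\pm\eta_n)\cap S^\perp$, then $T\alpha=\mp i\eta_n^{0,1}\alpha$. Hence
\[
\|\alpha-\Pi_{F_j}\alpha\|_{0,j}\le\kappa^{-1}\|T\alpha\|_{0,j}\le o(1)\|\alpha\|_{0,j}.
\]
For large $n$, it follows that $\Pi_{F_j}$ maps $F_j(\pm\eta_n)\cap S^\perp$ isomorphically onto a module $X^\pm_{j,n}\subset F_j$. By (D2) and \eqref{eq:nodrop}, $\dim X^\pm_{j,n}\ge\dim F_j-\eps$. Let $J^\pm_{j,n}$ be the inverse map. It satisfies $\|J^\pm_{j,n}v-v\|_{0,j}\le o(1)\|v\|$ and
\[
T(J^\pm_{j,n}v-v)=\mp i\eta_n^{0,1}J_{j,n}^\pm v .
\]
Since $\eta_n\to0$ in $C^\infty$, elliptic regularity gives the second estimate in \eqref{eq:amp2}.

Let $Y_j=F_j\ominus F_{j+1}$, with respect to the inner product of forms. By \eqref{eq:filt}, $\ell_j$ is injective on $Y_j$. By \eqref{eq:small}, there are $c>0$ and a module $Y_j'\subset Y_j$ of codimension at most $\eps$ on which $\|\ell_jv\|\ge c\|v\|$. Set
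\[
W_{j,n}=Y_j'\cap X^+_{j,n}\cap X^-_{j,n}.
\]
By (D2), its codimension in $Y_j$ is at most $3\eps$. Since $F_1=Y_1\oplus\dots\oplus Y_k\oplus F_{k+1}$, we obtain \eqref{eq:amp1} from \eqref{eq:filt}.
\end{proof}

\section{Asymptotic analysis of the oscillatory integrals}\label{sec:asym}
In this section $\langle\cdot,\cdot\rangle$ denotes an $L^2$ or $\ell^2$ inner product, and $H^{\pm1}$ norms are those of $E$-valued $(1,0)$-forms on $M$.

\begin{proposition}\label{prop:asym}
Let $1\le j,l\le k$. As $n\to\infty$, the following hold uniformly for $\alpha\in H^7(M;E\otimes L_j)$, $\beta\in H^7(M;E\otimes L_l)$ and $\mu\in H^1$:
\begin{align}
t_n^{\sigma_j+\sigma_l}\langle e_n^2\alpha,\beta\rangle&=\delta_{jl}\langle\ell_j\alpha,\ell_j\beta\rangle+o(1)\|\alpha\|_{7,j}\|\beta\|_{7,l},\label{eq:A1}\\
\|e_n^{\pm2}\alpha\|_{H^{-1}}&\le o(1)\,t_n^{-\sigma_j}\|\alpha\|_{7,j},\label{eq:A2}\\
\|e_n^2\mu\|_{H^{-1}}&\le o(1)\|\mu\|_{H^1}.\label{eq:A3}
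\end{align}
The first term on the right of \eqref{eq:A1} is understood to be zero if $j\ne l$. The estimate \eqref{eq:A3} also holds when $k=0$.
\end{proposition}

The proposition rests on the following local statement, whose proof is in the Appendix.

\begin{lemma}\label{lem:local}
Let $0\le a,b\le m$ be integers, $t\ge1$, $r=t^{-1/(m+1)}$ and $\Psi=2\im z^{m+1}$. For $f\in C_c^\infty(\{|z|<1\})$ set
\[
I_{ab}(f)=\int_\C e^{it\Psi}z^a\bar z^bf\,dx\,dy .
\]
Then, with constants depending only on $m$:
\begin{enumerate}
\item $|I_{ab}(f)|\le Cr^{a+b+2}\|f\|_{C^4}$.
\item If $a,b<m$ and $\sigma=(a+1)/(m+1)$, then
\[
I_{ab}(f)=r^{a+b+2}\Big(\delta_{ab}\frac{\pi\,\Gamma(\sigma)}{(m+1)\Gamma(1-\sigma)}f(0)+O\big(r\|f\|_{C^5}\big)\Big).
\]
\item $\|e^{\pm it\Psi}z^af\|_{H^{-1}(\C)}\le C\big(r^{a+4/3}+t^{-1}\big)\|f\|_{C^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:asym}]
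Cover $\Sigma$ by finitely many small coordinate discs as in \eqref{eq:chart}. We arrange that each point of $Z$ is the center of one disc and lies in no other. Take a subordinate partition of unity, trivialize $E$ by unitary frames, and lift everything to $M$. In the disc centered at $p$, Lemma \ref{lem:rec} gives
\[
e_n^2=\vartheta_n\,e^{2it_n\im z^{m_p+1}},\qquad \vartheta_n(z)=e_n(p)^2\exp\Big(-2i\int_0^z\eta_n\Big).
\]
The functions $\vartheta_n$ are bounded in $C^\infty$, and $\vartheta_n(0)\to1$ if $p\in Z$.

Consider one lift of this disc, with cutoff function $\chi$. Write $m=m_p$, $a=a_j(p)$, $b=a_l(p)$, $\alpha=z^af\,dz$ and $\beta=z^bf'dz$. The contribution of the disc to $\langle e_n^2\alpha,\beta\rangle$ is
\[
2I_{ab}\big(\chi\vartheta_n\,f\cdot\overline{f'}\big),\qquad t=t_n .
\]
By definition $r^{a+1}\le t_n^{-\sigma_j}$, and $r^{a+1}=o(t_n^{-\sigma_j})$ unless $p\in Z_j$. This includes the case $p\notin Z$, where $r^{a+1}=t_n^{-1}$. The same applies to $b$ and $\sigma_l$. By part (1) of Lemma \ref{lem:local}, the contribution is
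\[
o(t_n^{-\sigma_j-\sigma_l})\|f\|_{C^5}\|f'\|_{C^5}
\]
unless $p\in Z_j\cap Z_l$. In the remaining case $a,b<m$, and $a=b$ if and only if $j=l$. Part (2) and \eqref{eq:ell} then give the main term of \eqref{eq:A1} at this point, with an error of the same size. By Sobolev embedding, the sum of $\|f\|_{C^5}^2$ over all lifted discs is at most $C\|\alpha\|_{7,j}^2$, and similarly for $f'$. The Cauchy--Schwarz inequality now proves \eqref{eq:A1}.

For \eqref{eq:A2}, note that $r^{a+4/3}+t_n^{-1}=o(t_n^{-\sigma_j})$, because $\sigma_j<1$. Apply part (3) in each lifted disc and sum the squares, using that the discs have bounded overlap.

Finally, part (1) with $a=b=0$ shows that $e_n^2\to0$ weakly in $L^2(\Sigma)$. The embedding $W^{1,3/2}\subset L^2$ is compact on a disc. Hence $|\int e_n^2F|\le o(1)\|F\|_{W^{1,3/2}}$ for functions $F$ supported in one of the discs, and so also in any of their lifts. On each disc we have
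\[
\|\chi\,\mu\cdot\overline{\mu'}\|_{W^{1,3/2}}\le C\|\mu\|_{H^1}\|\mu'\|_{H^1}.
\]
Summing over the discs gives $|\langle e_n^2\mu,\mu'\rangle|\le o(1)\|\mu\|_{H^1}\|\mu'\|_{H^1}$, which is \eqref{eq:A3}.
\end{proof}

\section{Proof of Theorem \ref{thm:bundle}}\label{sec:proof}
Fix $\eps>0$. We show that for all large $n$
\begin{equation}\label{eq:goal}
\dim N_n\le h^++h^-+(3k+2)\eps .
\end{equation}
Together with Lemma \ref{lem:conj}, this proves the theorem. Below, constants and $o(1)$ terms may depend on $\eps$, but they are uniform in the sections involved.

By \eqref{eq:small} we can choose $\kappa>0$ such that the modules
\[
S_0=\ran1_{[0,\kappa^2)}(D^*D),\qquad S_1=\ran1_{(0,\kappa^2)}(DD^*)
\]
satisfy $\dim S_0\le h^-+\eps$ and $\dim S_1\le\eps$. Let $c$, $W_{j,n}$ and $J^\pm_{j,n}$ be given by Proposition \ref{prop:amp}, and put $W_n=\bigoplus_jW_{j,n}$. For $v=\sum_jv_j\in W_n$ define
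\[
J_n^\pm v=\sum_jJ^\pm_{j,n}v_j\in\ker D^*_{\pm\eta_n},\qquad
|v|_n^2=\sum_jt_n^{-2\sigma_j}\|v_j\|^2 .
\]

\subsection{Step 1: Separating the holomorphic part}
For $w\in N_n$ let $\xi=e_n^{-2}D_{\eta_n}w\in H^1$. By \eqref{eq:amp2}, $\Pi_{W_n}J_n^-$ is invertible on $W_n$ when $n$ is large. So there is a unique $v\in W_n$ such that
\[
\xi=\alpha+\mu,\qquad \alpha=J_n^-v,\qquad \mu\perp W_n .
\]
For fixed $n$, the $H^2$ and $L^2$ norms are equivalent on $N_n$. Therefore
\begin{equation}\label{eq:map}
w\mapsto\big(\Pi_{S_0}w,\ \Pi_{S_1}\mu,\ \Pi_{F_1\ominus W_n}\mu\big)
\end{equation}
is a morphism on $N_n$. By \eqref{eq:amp1}, the dimension of its target is at most the right side of \eqref{eq:goal}. By (D2), it suffices to show that \eqref{eq:map} is injective for large $n$.

Let $w$ be in its kernel. Recalling that $F_1=\ker D^*$, we have
\begin{equation}\label{eq:orth}
w\perp S_0,\qquad \mu\perp\ker D^*\oplus S_1 .
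\end{equation}
By \eqref{eq:Nn} and $D^*_{-\eta_n}\alpha=0$, these sections satisfy
\begin{equation}\label{eq:system}
D_{\eta_n}w=e_n^2(\alpha+\mu),\qquad 2D^*_{-\eta_n}\mu=-e_n^{-2}qw .
\end{equation}

\subsection{Step 2: Estimating the remainder}
By \eqref{eq:orth}, $\|\mu\|\le\kappa^{-1}\|D^*\mu\|$. Ellipticity and \eqref{eq:system} then give
\[
\|\mu\|_{H^1}\le C\|D^*\mu\|\le C\|w\|+o(1)\|\mu\| .
\]
So for large $n$
\begin{equation}\label{eq:mu}
\|\mu\|_{H^1}\le C\|w\| .
\end{equation}

Since $w\perp S_0$, we can write $w=D^*Dy$ with $\|y\|_{H^2}\le C\|w\|$. Then
\[
\|w\|^2=\langle Dw,Dy\rangle\le C\|Dw\|_{H^{-1}}\|w\| .
\]
Using \eqref{eq:system}, $\eta_n\to0$, \eqref{eq:A3} and \eqref{eq:mu}, we find
\[
\|w\|\le C\|e_n^2\alpha\|_{H^{-1}}+C\|e_n^2\mu\|_{H^{-1}}+o(1)\|w\|\le C\|e_n^2\alpha\|_{H^{-1}}+o(1)\|w\| .
\]
By \eqref{eq:amp2}, $\|J^\pm_{j,n}v_j\|_{7,j}\le C\|v_j\|$. Hence \eqref{eq:A2} gives $\|e_n^2\alpha\|_{H^{-1}}\le o(1)|v|_n$. We conclude that
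\begin{equation}\label{eq:rem}
\|w\|+\|\mu\|_{H^1}\le o(1)|v|_n .
\end{equation}

\subsection{Step 3: Positivity}
Let $\beta=J_n^+v$. Since $D^*_{\eta_n}\beta=0$, the first equation in \eqref{eq:system} yields
\begin{equation}\label{eq:identity}
0=\langle D_{\eta_n}w,\beta\rangle=\langle e_n^2\alpha,\beta\rangle+\langle\mu,e_n^{-2}\beta\rangle .
\end{equation}
By \eqref{eq:A2} and \eqref{eq:rem}, the last term satisfies
\[
|\langle\mu,e_n^{-2}\beta\rangle|\le C\|\mu\|_{H^1}\|e_n^{-2}\beta\|_{H^{-1}}\le o(1)|v|_n^2 .
\]
For the first term we apply \eqref{eq:A1} to each pair $J^-_{j,n}v_j$, $J^+_{l,n}v_l$. Together with \eqref{eq:amp2} this gives
\[
\re\langle e_n^2\alpha,\beta\rangle=\sum_jt_n^{-2\sigma_j}\|\ell_jv_j\|^2+o(1)|v|_n^2\ge\big(c^2-o(1)\big)|v|_n^2 .
\]
Thus \eqref{eq:identity} forces $v=0$ when $n$ is large, and then $w=0$ by \eqref{eq:rem}. If $k=0$, then $v=0$ from the start and \eqref{eq:rem} already suffices. This proves \eqref{eq:goal} and the theorem.\qed

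\section{Proofs of Theorem \ref{thm:scalar} and the corollaries}\label{sec:cor}
We first determine when $h^\pm$ vanish for line bundles. Complex conjugation shows that $h^-(E)=h^+(\overline E)$, and $\deg\overline E=-\deg E$.

\begin{lemma}\label{lem:line}
Let $\Sigma$ be oriented, let $G$ be infinite, and let $E$ be a line bundle.
\begin{enumerate}
\item If $\deg E\le0$, then $h^+=0$.
\item If $M$ is the universal cover and $\Sigma$ has genus $\gen\ge2$, then $h^+>0$ if and only if $\deg E>\gen-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\nabla^{0,1}$ makes $E$ a holomorphic line bundle. The space of holomorphic $L^2$ sections does not change if we multiply the metric of $E$ by a smooth positive function on $\Sigma$, or change the area form of $\Sigma$. By solving a Poisson equation on $\Sigma$, we may thus assume that the Chern curvature is a constant multiple of any chosen area form.

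If $\deg E\le0$, it follows that $|u|$ is subharmonic for every holomorphic section $u$. If also $u\in L^2$, then $u\to0$ at infinity by local elliptic estimates. Since $M$ is connected and noncompact, the maximum principle gives $u=0$.

For (2), choose the hyperbolic area form and identify $M$ with the unit disc. Then $E$ has a holomorphic frame on $M$ of squared length $(1-|z|^2)^{s}$, where $s=\deg E/(\gen-1)$. The holomorphic $L^2$ sections correspond to holomorphic functions $f$ with
\[
\int_{|z|<1}|f|^2(1-|z|^2)^{s-2}\,dx\,dy<\infty .
\]
If $s>1$, we can take $f=1$. If $s\le1$, then $f=0$, because the circular means of $|f|^2$ are nondecreasing in the radius.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scalar}]
Let $G'\subset G$ have finite index and map onto $\Z$. If $M$ is orientable, we replace $G'$ by its orientation preserving subgroup, which still maps onto a copy of $\Z$. If $M$ is not orientable, we replace $M$ by its orientation cover. The function $u$ lifts to this cover, and $G'$ acts on it freely, cocompactly and preserving orientation. In both cases we replace $\Sigma$ by $M/G'$.

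We can now apply Theorem \ref{thm:bundle} to the trivial line bundle with $\nabla=d+iA$. By Lemma \ref{lem:line}, $h^+=h^-=0$. Hence $\dim\ker(H-\lambda)=0$, and $u=0$ by (D1).

A closed surface with infinite fundamental group has positive first Betti number. So its fundamental group maps onto $\Z$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flux}]
If $|\deg E|\le\gen-1$, then $h^\pm=0$ by Lemma \ref{lem:line}, and Theorem \ref{thm:bundle} applies. Otherwise one of $\nabla^{0,1}$ and $\nabla^{1,0}$ has a nonzero $L^2$ kernel. If $T$ denotes this operator, then $2T^*T=\nabla^*\nabla+V$, where $V$ is a smooth real curvature term.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ac}]
After replacing $\Sigma$ by a finite covering, we have $G=\Z^d$ with $d\ge1$. Let $\omega_1,\dots,\omega_d$ be closed forms on $\Sigma$ representing the coordinate homomorphisms. By the Floquet transform, $H$ is unitarily equivalent to the direct integral over $\theta\in[0,2\pi]^d$ of operators $H_\theta$. Here $H_\theta$ is the operator \eqref{eq:H} on $\Sigma$ with magnetic potential $A+\sum\theta_j\omega_j$.

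Fix $\theta_2,\dots,\theta_d$. By the Kato--Rellich theory of self-adjoint analytic families with compact resolvent, the eigenvalues of $H_\theta$ are given by countably many real analytic functions of $\theta_1\in\R$. Suppose one of them is constant. Then the direct integral over $\theta_1$ has an eigenvalue, see \cite[Section XIII.16]{RS}. This direct integral is the operator \eqref{eq:H} on the $\Z$-covering defined by $\omega_1$, with magnetic potential $A+\sum_{j\ge2}\theta_j\omega_j$. This contradicts Theorem \ref{thm:scalar}.

Preimages of null sets under nonconstant real analytic functions are null. By Fubini's theorem, the spectrum of $H_\theta$ therefore misses a given Borel null set for almost every $\theta$. The spectral projection of $H$ for that set is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mult}]
Let $\Delta$ be the Laplacian of the universal cover of $\Sigma$. It suffices to treat eigenvalues $\lambda_n\to\lambda$ of $\Delta_{\Sigma_n}$, with multiplicities $\nu_n$. Fix an even Schwartz function $f\ge0$ with $f(0)=1$ and with compactly supported Fourier transform. Put
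\[
f_R(x)=f\big(R(x-\sqrt\lambda)\big)+f\big(R(x+\sqrt\lambda)\big).
\]
By finite speed of propagation for the wave equation, for fixed $R$ and large $n$ we have
\[
\tr f_R\big(\sqrt{\Delta_{\Sigma_n}}\big)=d_n\tr_Gf_R\big(\sqrt\Delta\big).
\]
Hence $\limsup\nu_n/d_n\le\tr_Gf_R(\sqrt\Delta)$. As $R\to\infty$, dominated convergence shows that the right side has a limit which is at most $2\dim\ker(\Delta-\lambda)$. This is zero by Theorem \ref{thm:scalar}.
\end{proof}

\appendix
\section{Calculations at a degenerate critical point}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Let $\chi\in C_c^\infty(\{|z|<1\})$ be radial and equal to $1$ for $|z|\le1/2$.

(1) We use a smooth dyadic partition of unity. The piece supported in $|z|\le 2r$ contributes at most $Cr^{a+b+2}\|f\|_{C^0}$. On the shell $|z|\sim2^\nu r$, where $\nu\ge0$ and $2^\nu r\le C$, we rescale to unit size. The phase becomes $2^{\nu(m+1)}\Psi$, and $\Psi$ has no critical points on the unit shell. Four integrations by parts bound this piece by
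\[
C(2^\nu r)^{a+b+2}\,2^{-4\nu(m+1)}\|f\|_{C^4}.
\]
Since $a+b+2\le2(m+1)$, the sum over $\nu$ converges and gives (1).

(2) Write $f=f(0)\chi+zf_1+\bar zf_2$, where $f_1,f_2$ are smooth, supported in the unit disc, and satisfy $\|f_j\|_{C^4}\le C\|f\|_{C^5}$. By (1), the last two terms contribute $O(r^{a+b+3}\|f\|_{C^5})$.

The rotation $z\mapsto e^{2\pi i/(m+1)}z$ preserves $\Psi$ and $\chi$. As $|a-b|<m+1$, this shows that $I_{ab}(\chi)=0$ for $a\ne b$. For $a=b$ the substitution $w=z^{m+1}$ gives
\[
I_{aa}(\chi)=\frac1{m+1}\int_\C e^{2it\im w}\,|w|^{2\sigma-2}\,\tilde\chi(w)\,dA(w),
\]
where $dA$ is Lebesgue measure and $\tilde\chi\in C_c^\infty(\C)$ equals $1$ near zero. Since $0<\sigma<1$, the Fourier transform of $|w|^{2\sigma-2}$ is
\[
\pi\,2^{2\sigma}\frac{\Gamma(\sigma)}{\Gamma(1-\sigma)}\,|\xi|^{-2\sigma}.
\]
The function $(1-\tilde\chi)|w|^{2\sigma-2}$ is a smooth symbol, so its Fourier transform decreases rapidly at infinity. Evaluating at $|\xi|=2t$ and using $t^{-2\sigma}=r^{2a+2}$, we obtain (2).

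(3) We use that $L^{3/2}(\C)\subset H^{-1}(\C)$. The function $\chi(z/r)z^af$ has $L^{3/2}$ norm at most $Cr^{a+4/3}\|f\|_{C^0}$. For the remaining part, let $h=(1-\chi(z/r))z^{a-m}f$. Since $\p_ze^{\pm it\Psi}=\pm(m+1)tz^me^{\pm it\Psi}$, we have
\[
e^{\pm it\Psi}\big(1-\chi(z/r)\big)z^af=\pm\frac1{(m+1)t}\Big(\p_z\big(e^{\pm it\Psi}h\big)-e^{\pm it\Psi}\p_zh\Big).
\]
The $H^{-1}$ norm of the right side is at most $Ct^{-1}(\|h\|_{L^2}+\|dh\|_{L^{3/2}})$. By the Sobolev inequality on the unit disc, this is at most $Ct^{-1}\|dh\|_{L^{3/2}}$. The function $h$ is supported in $r/2\le|z|\le1$, and $|dh|\le C|z|^{a-m-1}\|f\|_{C^1}$ there. Therefore
\[
\|dh\|_{L^{3/2}}\le C\big(r^{a-m+1/3}+1\big)\|f\|_{C^1}.
\]
Since $t^{-1}=r^{m+1}$, this proves (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aom} K. Aomoto, \emph{Point spectrum on a quasi homogeneous tree}, Pacific J. Math. 147 (1991).

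\bibitem{Ati} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976).

\bibitem{BMP} W. Ballmann, M. Mukherjee and P. Polymerakis, \emph{On the spectrum of certain Hadamard manifolds}, SIGMA 19 (2023).

\bibitem{BS} M. Sh. Birman and T. A. Suslina, \emph{The two-dimensional periodic magnetic Hamiltonian is absolutely continuous}, St. Petersburg Math. J. 9 (1998).

\bibitem{BSV} C. Bordenave, A. Sen and B. Vir\'ag, \emph{Mean quantum percolation}, J. Eur. Math. Soc. 19 (2017).

\bibitem{Buk} A. L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. 16 (2008).

\bibitem{CLT} C. I. C\^arstea, T. Liimatainen and L. Tzou, \emph{The Calder\'on problem on Riemannian surfaces and of minimal surfaces}, arXiv preprint, 2024.

\bibitem{CS} W. Craig and B. Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. 90 (1983).

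\bibitem{Don} H. Donnelly, \emph{Negative curvature and embedded eigenvalues}, Math. Z. 203 (1990).

\bibitem{DG} H. Donnelly and N. Garofalo, \emph{Riemannian manifolds whose Laplacians have purely continuous spectrum}, Math. Ann. 293 (1992).

\bibitem{GZ} R. I. Grigorchuk and A. \.Zuk, \emph{The lamplighter group as a group generated by a 2-state automaton, and its spectrum}, Geom. Dedicata 87 (2001).

\bibitem{GT} C. Guillarmou and L. Tzou, \emph{Identification of a connection from Cauchy data on a Riemann surface with boundary}, Geom. Funct. Anal. 21 (2011).

\bibitem{HS} U. Haagerup and H. Schultz, \emph{Brown measures of unbounded operators affiliated with a finite von Neumann algebra}, Math. Scand. 100 (2007).

\bibitem{KOS} T. Kobayashi, K. Ono and T. Sunada, \emph{Periodic Schr\"odinger operators on a manifold}, Forum Math. 1 (1989).

\bibitem{Kuc} P. Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. 53 (2016).

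\bibitem{KL} P. Kuchment and S. Levendorski\u{\i}, \emph{On the structure of spectra of periodic elliptic operators}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{LM} C. Letrouit and S. Machado, \emph{Maximal multiplicity of Laplacian eigenvalues in negatively curved surfaces}, Geom. Funct. Anal. 34 (2024).

\bibitem{Luc} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem{Luc2} W. L\"uck, \emph{Twisting $L^2$-invariants with finite-dimensional representations}, J. Topol. Anal. 10 (2018).

\bibitem{Mor} A. Morame, \emph{Absence of singular spectrum for a perturbation of a two-dimensional Laplace--Beltrami operator with periodic electromagnetic potential}, J. Phys. A 31 (1998).

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}, Academic Press, 1978.

\bibitem{Tho} L. E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. 33 (1973).

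\bibitem{Xav} F. Xavier, \emph{Convexity and absolute continuity of the Laplace--Beltrami operator}, Math. Ann. 282 (1988).

\end{thebibliography}

\end{document}
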